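# Euclidean space is determined by its scattering phase and by its resonances

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $(M,g)$ be a complete Riemannian manifold of dimension $n\ge 3$ which coincides with $\mathbb R^n$ outside a compact set, with arbitrary metric and topology inside. We prove that $(M,g)$ is Euclidean space if it has the scattering phase of Euclidean space, and also if it has only finitely many resonances. In odd dimensions we obtain a sum rule which expresses a power sum of the resonances by a nonnegative geometric quantity, vanishing only for the Euclidean metric. In even dimensions, every other metric has a resonance on each nonphysical sheet. Earlier results of this kind used heat invariants and were confined to low dimensions or to special metrics. Ours rest on an invariant of low frequency which is built from harmonic coordinates.

## Introduction

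Many Riemannian manifolds cannot be told apart by the Laplace spectrum, and some of them lie very close to the standard ones. D. Schueth [Sch] found continuous isospectral families on $S^n\times S^3\times S^3$ in every neighbourhood of the product metric, and C. Gordon [Go] found such families on spheres. The method also works on noncompact manifolds: Gordon and P. Perry constructed, in high dimensions, continuous families of compactly supported perturbations of the Euclidean metric with constant scattering phase (see [GPS]). But, as noted in [Sch], the standard metric itself takes no part in these deformations. The question remains whether the model spaces are determined by their spectral data among all manifolds.

For round spheres, S. Tanno [Ta] proved this up to dimension six. The main tool is the heat invariant
$$a_2=\tfrac1{360}\int\big(5\,\mathrm{scal}^2-2\|\mathrm{Ric}\|^2+2\|R\|^2\big).$$
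In its integrand the traceless Ricci tensor enters with the factor $2(6-n)/(n-2)$, so the argument stops at $n=7$. In higher dimensions there are local results, such as R. Kuwabara's [Ku] for flat metrics.

For Euclidean space the role of the eigenvalues is played by the scattering phase and by the resonances. The Euclidean metric has phase zero and no resonances, and one asks whether any other metric can share these properties. For smooth real potentials in odd dimensions, the existence of infinitely many resonances was shown by R. Melrose [Me] and by A. Sá Barreto and M. Zworski [SBZ]; there the relevant heat invariant is always definite. For metrics one meets the dimensional barrier just described. Sá Barreto and S.-H. Tang [SBT] treated $\mathbb R^3$, and later work of Tang covered further low dimensions and restricted classes of metrics. Other existence theorems assume a change of volume, a suitable closed geodesic, or a nonvanishing heat invariant [SZ2], [SB], [Ch2]. To our knowledge, the general case has remained open.

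We settle it without any assumption on curvature, topology, or geodesic flow. The terms used below are defined in Section one.

MAIN THEOREM. *Let $n\ge3$, and let $(M,g)$ be a compact perturbation of $\mathbb R^n$ which is not isometric to Euclidean space.*

(i) *The scattering phase satisfies*
$$\sigma(\lambda)=\alpha\lambda^n+\beta\lambda^{n+2}+o(\lambda^{n+2})\quad\text{as }\lambda\searrow0,\qquad\text{with }\beta>0 .$$

(ii) *If $n$ is odd, the resonances $\lambda_j$ satisfy*
$$\sum_j\lambda_j^{-n-2}=\pi i\,(n+2)\,\beta\qquad\text{and}\qquad\sum_j|\lambda_j|^{-1}=\infty .$$

(iii) *If $n$ is even, each nonphysical sheet contains a resonance.*

*In particular, $(M,g)$ has nonzero scattering phase and infinitely many resonances.*

This is the noncompact counterpart of the problem for spheres and flat tori. We do not solve that closed problem; for closed manifolds we obtain only Corollary 3.4.

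The idea is to listen at low instead of high frequency. We compare the true scattering solutions with the waves $e^{i\langle k,u\rangle}$, where $u:M\to\mathbb R^n$ is the harmonic map asymptotic to the Euclidean coordinates. This gives an exact formula for the forward scattering amplitude. It identifies $\beta$ with a squared $H^{-1}$ norm of the tensor $\langle du_i,du_j\rangle-\delta_{ij}$.

The formula is an instance of Kohn's variational principle [Ko]. The sign of $\beta$ is analogous to the sign of the Burnett coefficients of periodic media [COV]. The passage from one resonance to infinitely many in odd dimensions follows [Me] and [SB]. The determinants used in even dimensions come from work of T. Christiansen and P. Hislop [CH].

Section one collects the scattering theory that we need. In Section two we define the nonnegative invariant and characterize its vanishing. Section three relates it to the scattering phase. Sections four and five treat resonances in odd and even dimensions, respectively.

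## 1. Preliminaries

1.1 *Definition.* Let $n\ge3$. A *compact perturbation of $\mathbb R^n$* is a smooth, connected, complete Riemannian manifold $(M,g)$ without boundary, together with an isometry $x$ from the complement of a compact set $K$ onto $\{|x|>r_0\}\subset\mathbb R^n$. For $\varrho>r_0$ put $M_\varrho:=K\cup\{r_0<|x|\le\varrho\}$.

Let $\Delta\ge0$ be the Laplacian, and let $R(\lambda):=(\Delta-\lambda^2)^{-1}$ for $\operatorname{Im}\lambda>0$. We write $R_0(\lambda)$ for the resolvent on $\mathbb R^n$. As a map $L^2_{\rm comp}\to L^2_{\rm loc}$, the family $R(\lambda)$ continues meromorphically to $\mathbb C$ if $n$ is odd, and to the Riemann surface of the logarithm if $n$ is even [SZ1], [DZ]. Its poles are the *resonances*. For even $n$, the *nonphysical sheets* are the sets $\{m\pi<\arg\lambda<(m+1)\pi\}$ with $m\in\mathbb Z\setminus\{0\}$.

Let $\langle x\rangle$ be a smooth positive function on $M$ which equals $|x|$ near infinity, and put $L^2_s:=\langle x\rangle^{-s}L^2(M)$. Scalar products of functions are antilinear in the second argument. On $\mathbb C^n$, the symbol $\langle\,,\rangle$ denotes the bilinear extension of the Euclidean product.

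The following facts are known.

1.2 PROPOSITION. (i) *$\Delta$ has no $L^2$ eigenvalues.*

(ii) *For $s>1$, the family $R(\lambda):L^2_s\to L^2_{-s}$ extends norm continuously to the closed half plane $\operatorname{Im}\lambda\ge0$, including $\lambda=0$.*

(iii) *For $\zeta\in C_c^\infty(M)$ there is a constant $C$ such that $\|\zeta R(\lambda)\zeta\|_{L^2\to L^2}\le Ce^{C|\lambda|}$ for $\operatorname{Im}\lambda\ge0$.*

Part (i) follows from Rellich's theorem and unique continuation. For (ii) on $\mathbb R^n$ see [JK], [Je]. On $M$, the cut-off resolvent is continuous on the closed half plane [DZ], [SW]; the point $0$ is regular because a harmonic function which tends to zero at infinity vanishes. The usual gluing identity, which expresses $R$ through its cut-off and $R_0$, then gives (ii). Part (iii) is due to Burq [Bu] and Cardoso and Vodev [CV].

1.3 *Definitions and Notation.* (i) Fix a smooth real function $\chi$ which vanishes near $K$ and equals $1$ near infinity. For $k\in\mathbb C^n$ put
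$$e_k:=\chi e^{i\langle k,x\rangle},\qquad F_k:=(\Delta-\langle k,k\rangle)e_k=[\Delta,\chi]e^{i\langle k,x\rangle}.$$
The functions $F_k$ are supported in a fixed compact set. For $\operatorname{Im}\lambda\ge0$ and $\theta,\omega\in S^{n-1}$ define
$$(1)\qquad T(\lambda;\theta,\omega):=\int_M F_{\lambda\omega}\,e_{-\lambda\theta}-\int_M\big(R(\lambda)F_{\lambda\omega}\big)\,F_{-\lambda\theta}.$$
Let $A(\lambda)$ be the operator on $L^2(S^{n-1})$ with kernel
$$-i\gamma\lambda^{n-2}\,T(\lambda;\theta,\omega),\qquad\gamma:=\tfrac12(2\pi)^{1-n}.$$
For $\lambda>0$, the operator $S(\lambda):=1+A(\lambda)$ is the *scattering matrix*, and it is unitary; (1) is its standard stationary representation [Ya].

(ii) For $m\in\mathbb Z$ put $D_m(\lambda):=\det(1+mA(\lambda))$. The *scattering phase* is the continuous real function $\sigma$ on $[0,\infty)$ with $\sigma(0)=0$ and $\det S(\lambda)=e^{2\pi i\sigma(\lambda)}$. The next lemma shows that these definitions make sense.

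(iii) Let $p_t$ be the heat kernel of $M$, and put
$$H(t):=\int_M\big(p_t(y,y)-(4\pi t)^{-n/2}\big)\,dy .$$
The Birman–Krein formula (see [Ch1], [DZ]) states that
$$(2)\qquad\int_0^\infty e^{-t\lambda^2}\sigma'(\lambda)\,d\lambda=v\,(4\pi t)^{-n/2}+H(t),$$
where $v$ is the difference between the volumes of $M_\varrho$ and of the Euclidean ball of radius $\varrho$. For $t\searrow0$ there is the usual expansion $H(t)\sim(4\pi t)^{-n/2}\sum_{l\ge1}a_lt^l$.

1.4 LEMMA. (i) *$A(\lambda)$ is continuous in trace norm for $\operatorname{Im}\lambda\ge0$, holomorphic for $\operatorname{Im}\lambda>0$, and $A(0)=0$.*

(ii) *$\log|D_m(\lambda)|\le C_m(1+|\lambda|)^n$ for $\operatorname{Im}\lambda\ge0$.*

(iii) *$D_m(-\bar\lambda)=\overline{D_m(\lambda)}$ if $n$ is odd, and $D_m(-\bar\lambda)=\overline{D_{-m}(\lambda)}$ if $n$ is even.*

*Proof.* By 1.2(ii), the kernel (1) is smooth in $(\theta,\omega)$. All its derivatives are continuous in $\lambda$, and holomorphic for $\operatorname{Im}\lambda>0$. This gives (i).

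The right hand side of (1) is an entire function of $\theta\in\mathbb C^n$. By 1.2(iii) it is bounded by $Ce^{C|\lambda|}$ for $|\theta|\le2$. On the unit sphere it therefore differs from its Taylor polynomial of degree $l$ in $\theta$ by at most $Ce^{C|\lambda|}2^{-l}$. Polynomials of degree $\le l$ restrict to a space of dimension $O(l^{n-1})$ on the sphere. Hence the singular values of $A(\lambda)$ satisfy
$$s_j\le C\exp\big(C|\lambda|-j^{1/(n-1)}/C\big).$$
Now (ii) follows from $|D_m|\le\prod_j(1+|m|s_j)$.

Complex conjugation of (1) gives $T(-\bar\lambda;\theta,\omega)=\overline{T(\lambda;\theta,\omega)}$. So the kernel of $A(-\bar\lambda)$ is $(-1)^{n+1}$ times the conjugate of the kernel of $A(\lambda)$, which proves (iii). □

## 2. Harmonic coordinates and a nonnegative invariant

From now on we fix a number $s$ with $1<s<n/2$. This is where we use $n\ge3$.

2.1 LEMMA. *There is a unique harmonic map $u=(u_1,\dots,u_n):M\to\mathbb R^n$ such that $w:=u-x$ tends to zero at infinity. Moreover,*
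$$(3)\qquad w=O(|x|^{1-n}),\qquad\nabla w=O(|x|^{-n}).$$

*Proof.* Uniqueness follows from the maximum principle. For existence put $u_i:=\chi x_i-R(0)\Delta(\chi x_i)$. This function is harmonic. Near infinity, $w_i=u_i-x_i$ is harmonic and lies in $L^2_{-s}$. Since $s<n/2$, its expansion in spherical harmonics contains neither growing nor constant terms.

The flux of $u_i$ through $\partial M_\varrho$ vanishes because $u_i$ is harmonic on $M_\varrho$. The flux of $x_i$ vanishes too. Thus the term $|x|^{2-n}$ is also absent, and (3) follows. □

2.2 *Definition.* For $k\in\mathbb R^n$ let
$$V_k:=\|d\langle k,u\rangle\|^2-|k|^2=\sum_{i,j}k_ik_j\big(\langle du_i,du_j\rangle-\delta_{ij}\big).$$
By (3) we have $|V_k|\le C|k|^2\langle x\rangle^{-n}$, and thus $V_k\in L^2_s$. In view of 1.2(ii) we may define
$$\mathcal E(M,g):=\int_{S^{n-1}}\big\langle R(0)V_\omega,V_\omega\big\rangle\,d\omega .$$

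2.3 PROPOSITION. *$\mathcal E(M,g)\ge0$, with equality if and only if $(M,g)$ is isometric to Euclidean space.*

*Proof.* For $0\ne f\in L^2_s$, the spectral theorem gives
$$\langle R(0)f,f\rangle=\lim_{\kappa\searrow0}\langle(\Delta+\kappa^2)^{-1}f,f\rangle\ge\langle(\Delta+1)^{-1}f,f\rangle>0 .$$
So $\mathcal E\ge0$. Since $V_\omega$ depends continuously on $\omega$, equality holds exactly if all $V_\omega$ vanish, that is, if $\langle du_i,du_j\rangle=\delta_{ij}$ everywhere. In that case $u$ is a local isometry from a complete connected manifold to $\mathbb R^n$. It is therefore a covering, and hence an isometry.

Conversely, an isometry $M\to\mathbb R^n$ agrees with $x$ on the end after composition with a rigid motion. It then equals $u$, and all $V_\omega$ vanish. □

## 3. The scattering phase

The following identity is the key to the paper. It is exact at every frequency.

3.1 PROPOSITION. *There is a real quadratic form $Q$ on $\mathbb R^n$ such that for all $\lambda>0$, $\omega\in S^{n-1}$, and $k=\lambda\omega$,*
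$$(4)\qquad T(\lambda;\omega,\omega)=Q(k)-\big\langle R(\lambda)\,V_ke^{i\langle k,u\rangle},\,V_ke^{i\langle k,u\rangle}\big\rangle .$$

*Proof.* Fix $k$, and abbreviate
$$e:=e_k,\qquad F:=F_k,\qquad\psi:=e^{i\langle k,u\rangle},\qquad b:=V_k\psi .$$
Since $u$ is harmonic, $(\Delta-\lambda^2)\psi=b$. Put $\varphi:=\psi-e$ and $h:=(\Delta-\lambda^2)\varphi=b-F$. Near infinity we have
$$\varphi=e\,\eta,\qquad\eta:=e^{i\langle k,w\rangle}-1=O(|x|^{1-n}).$$
Thus $\varphi\in L^2$, because $n\ge3$. Also $h\in L^2$, so $\varphi$ lies in the domain of $\Delta$.

For $\varepsilon>0$ let $R_\pm:=(\Delta-\lambda^2\mp i\varepsilon)^{-1}$. Then $R_\pm h=\varphi\pm i\varepsilon R_\pm\varphi$. By the spectral theorem and 1.2(i), this converges to $\varphi$ in $L^2$ as $\varepsilon\searrow0$. We pass to the limit in
$$\langle R_+F,F\rangle=\langle R_+b,b\rangle-\langle b,R_-h\rangle-\langle R_+h,F\rangle ,$$
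using 1.2(ii) and $b,F\in L^2_s$. The result is
$$\langle R(\lambda)F,F\rangle=\langle R(\lambda)b,b\rangle-\langle b,\varphi\rangle-\langle\varphi,F\rangle .$$
By (1) we have $T(\lambda;\omega,\omega)=\langle F,e\rangle-\langle R(\lambda)F,F\rangle$. Hence (4) holds with $Q(k)$ replaced by
$$T_0(k):=\langle F,e\rangle+\langle\varphi,F\rangle+\langle b,\varphi\rangle .$$

It remains to show that $T_0$ is a real quadratic form. Since $|\psi|=1$, we have
$$V_k=b\bar\psi=b\bar\varphi+F\bar e+h\bar e .$$
We integrate over $M_\varrho$ for large $\varrho$ and apply Green's formula to the last term. With $r=|x|$ this gives
$$\int_{M_\varrho}V_k=\int_{M_\varrho}b\bar\varphi+\langle F,e\rangle+\langle\varphi,F\rangle+\int_{r=\varrho}\big(\varphi\,\partial_r\bar e-\bar e\,\partial_r\varphi\big).$$
By (3), the boundary integrand equals
$$-2i\langle k,x/r\rangle\,\eta-\partial_r\eta=2\langle k,x/r\rangle\langle k,w\rangle+O(r^{-n}).$$
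The error term contributes $O(1/\varrho)$ to the integral. Therefore
$$T_0(k)=\lim_{\varrho\to\infty}\Big(\int_{M_\varrho}V_k-2\int_{r=\varrho}\langle k,x/r\rangle\langle k,w\rangle\Big).$$
This is a pointwise limit of real quadratic forms in $k$, and so it is itself such a form. □

3.2 THEOREM. *Put*
$$\alpha:=-\frac1{2(2\pi)^n}\int_{S^{n-1}}Q(\omega)\,d\omega,\qquad\beta:=\frac{\mathcal E(M,g)}{2(2\pi)^n}.$$
*Then for every $m\in\mathbb Z$,*
$$(5)\qquad\log D_m(\lambda)=2\pi i\,m\,\big(\alpha\lambda^n+\beta\lambda^{n+2}\big)+o(\lambda^{n+2})\quad\text{as }\lambda\searrow0 .$$
*In particular, $\sigma(\lambda)=\alpha\lambda^n+\beta\lambda^{n+2}+o(\lambda^{n+2})$.*

*Proof.* We have $V_{\lambda\omega}=\lambda^2V_\omega$. By dominated convergence, $V_\omega e^{i\lambda\langle\omega,u\rangle}$ tends to $V_\omega$ in $L^2_s$ as $\lambda\searrow0$, uniformly in $\omega$. So (4) and 1.2(ii) give
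$$T(\lambda;\omega,\omega)=\lambda^2Q(\omega)-\lambda^4\langle R(0)V_\omega,V_\omega\rangle+o(\lambda^4),$$
again uniformly in $\omega$. Integration over the sphere yields
$$\operatorname{tr}A(\lambda)=2\pi i\big(\alpha\lambda^n+\beta\lambda^{n+2}\big)+o(\lambda^{n+2}).$$

Since $1+A$ is unitary and $\alpha,\beta$ are real, the Hilbert–Schmidt norm satisfies
$$\|A\|_2^2=-2\operatorname{Re}\operatorname{tr}A=o(\lambda^{n+2}).$$
Finally, $|\log D_m-m\operatorname{tr}A|\le m^2\|A\|_2^2$ as soon as $\|mA\|\le\frac12$. This proves (5). □

Together with Proposition 2.3, this is part (i) of the Main Theorem. We note two consequences for the heat kernel.

3.3 COROLLARY. *If $H(t)=0$ for all $t>0$, then $(M,g)$ is Euclidean space.*

*Proof.* By (2) and the uniqueness of Laplace transforms, $\sigma$ is a constant multiple of $\lambda^n$. Hence $\beta=0$, and Proposition 2.3 applies. □

3.4 COROLLARY. *Suppose that $(M,g)$ is not Euclidean space, and let $\Gamma\subset\mathbb R^n$ be a lattice. For large $L$, let $M^L$ be the closed manifold obtained from the flat torus $\mathbb R^n/L\Gamma$ by replacing a ball of fixed radius $\varrho>r_0$ with $M_\varrho$. Then for all sufficiently large $L$, the manifold $M^L$ is not isospectral to any flat torus.*

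*Proof.* Let $Z_L$ be the heat trace and $v_L$ the volume of $M^L$. By the Gaussian estimates which express the locality of the heat kernel,
$$Z_L(t)-v_L(4\pi t)^{-n/2}\to H(t)\quad\text{as }L\to\infty$$
for each $t>0$. Suppose that along a sequence $L\to\infty$, the manifold $M^L$ is isospectral to a flat torus $\mathbb R^n/\Gamma_L$. By Poisson summation, the left hand side then equals
$$(4\pi t)^{-n/2}\,v_L\,\vartheta_L(t),\qquad\vartheta_L(t):=\sum_{0\ne y\in\Gamma_L}e^{-|y|^2/4t}.$$
So $v_L\vartheta_L(2t)$ is bounded. Since $\vartheta_L(t)\le\vartheta_L(2t)^2$ and $v_L\to\infty$, we get $v_L\vartheta_L(t)\to0$. Hence $H\equiv0$, contradicting Corollary 3.3. □

## 4. Resonances in odd dimensions

Throughout this section $n$ is odd. The resonances $\lambda_j$ are listed with multiplicity. They lie in the open lower half plane by 1.2(ii), and the list is invariant under $\lambda\mapsto-\bar\lambda$. We use the following known factorization.

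4.1 PROPOSITION ([Vo], [Zw], [PZ]). *The number of resonances with $|\lambda_j|\le r$ is $O(r^n)$, and*
$$(6)\qquad\det S(\lambda)=e^{G(\lambda)}\,\frac{P(-\lambda)}{P(\lambda)},\qquad P(\lambda):=\prod_j\Big(1-\frac\lambda{\lambda_j}\Big)\exp\Big(\sum_{l=1}^n\frac{\lambda^l}{l\lambda_j^l}\Big),$$
*where $G$ is a polynomial of degree at most $n$.*

4.2 THEOREM. *We have*
$$\sum_j\lambda_j^{-n-2}=\pi i\,(n+2)\,\beta=\frac{i\,(n+2)}{4(2\pi)^{n-1}}\;\mathcal E(M,g).$$
*In particular, if there are no resonances then $(M,g)$ is Euclidean space.*

*Proof.* Near $0$ we have $\log P(\lambda)=-\sum_{l>n}l^{-1}\lambda^l\sum_j\lambda_j^{-l}$. Since $n+2$ is odd, (6) shows that the Taylor coefficient of $\lambda^{n+2}$ in $\log\det S$ is $\frac2{n+2}\sum_j\lambda_j^{-n-2}$. By (5), this coefficient is $2\pi i\beta$. The last statement follows from Proposition 2.3. □

The next proposition completes part (ii) of the Main Theorem.

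4.3 PROPOSITION. *If $\sum_j|\lambda_j|^{-1}<\infty$, then there are no resonances at all.*

*Proof.* Under this assumption the exponential factors in $P$ can be absorbed into $G$. We take the logarithmic derivative of (6) and use the symmetry of the resonances. For real $\lambda$ this gives
$$\sigma'(\lambda)=q(\lambda)+\mu(\lambda),\qquad\mu(\lambda):=\frac1\pi\sum_j\frac{|\operatorname{Im}\lambda_j|}{|\lambda-\lambda_j|^2},$$
where $q$ is a polynomial. The function $\mu$ is even, and so is $\sigma'$ by 1.4(iii). Hence $q$ is even.

Put $f(t):=\int_0^\infty e^{-t\lambda^2}\mu(\lambda)\,d\lambda$. By (2), and because $n$ is odd and $q$ is even, $f$ has an asymptotic expansion for $t\searrow0$ in which only odd powers of $\sqrt t$ occur.

On the real line,
$$e^{-t\lambda^2}\le\frac1{1+t\lambda^2}=\operatorname{Re}\frac1{1+i\sqrt t\,\lambda}.$$
The right hand side is bounded and harmonic in the lower half plane, and each summand of $\mu$ is a Poisson kernel. Therefore
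$$\sqrt t\,f(t)\le\frac{\sqrt t}2\sum_j\operatorname{Re}\frac1{1+i\sqrt t\,\lambda_j}\le\frac12\sum_j\min\big(\sqrt t,\,|\lambda_j|^{-1}\big).$$
By dominated convergence this tends to $0$ as $t\searrow0$. So the expansion of $f$ contains no negative powers. As it has no constant term either, $f(t)\to0$.

By monotone convergence, on the other hand, $f(t)$ tends to $\int_0^\infty\mu$, which is half the number of resonances. □

## 5. Resonances in even dimensions

Throughout this section $n$ is even and $m$ is a nonzero integer. We first relate the zeros of $D_m$ to resonances. This relation is known (compare [CH]); we include a proof to fix the conventions.

5.1 LEMMA. *If $0<\arg\lambda<\pi$ and $D_m(\lambda)=0$, then $\lambda':=e^{im\pi}\lambda$ is a resonance.*

*Proof.* Choose $f\neq0$ with $f+mA(\lambda)f=0$. Put
$$Ef(x):=\int_{S^{n-1}}e^{i\lambda\langle\omega,x\rangle}f(\omega)\,d\omega,\qquad F:=\int_{S^{n-1}}F_{\lambda\omega}f(\omega)\,d\omega,\qquad y:=R(\lambda)F .$$
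Then $\Psi:=\chi Ef-y$ satisfies $(\Delta-\lambda^2)\Psi=0$. It is not zero. Otherwise $Ef$ would be an $L^2$ solution of the same equation on $\mathbb R^n$, so that $Ef=0$ and hence $f=0$.

Let $\chi_1$ be a smooth function which equals $1$ near infinity and is such that $\chi=1$ near its support. Put $h:=[\Delta,\chi_1]y$. Then $h$ has compact support, and $\chi_1y=R_0(\lambda)h$. Integration by parts gives
$$\begin{aligned}\int h\,e^{-i\lambda\langle\theta,x\rangle}&=\int y\,(\Delta-\lambda^2)\big((\chi-\chi_1)e^{-i\lambda\langle\theta,x\rangle}\big)-\int y\,F_{-\lambda\theta}\\&=\int F\,e_{-\lambda\theta}-\int y\,F_{-\lambda\theta}=\int T(\lambda;\theta,\omega)f(\omega)\,d\omega .\end{aligned}$$
For even $n$, the continuation formula for Hankel functions says that the kernel of $R_0(\lambda')-R_0(\lambda)$ is
$$-im\gamma\lambda^{n-2}\int_{S^{n-1}}e^{i\lambda\langle\theta,x-x'\rangle}\,d\theta .$$
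Consequently $R_0(\lambda')h=\chi_1y+mE(A(\lambda)f)=\chi_1y-Ef$. Thus $\Psi=-R_0(\lambda')h$ outside a compact set.

Let $\chi_2$ be a smooth function which equals $1$ near infinity and is supported where this equality holds. For $\nu$ on the logarithmic surface put
$$\Psi_\nu:=(1-\chi_2)\Psi-\chi_2R_0(\nu)h,\qquad f_\nu:=(\Delta-\nu^2)\Psi_\nu .$$
The family $f_\nu$ is holomorphic, is supported in a fixed compact set, and vanishes at $\nu=\lambda'$. For $0<\arg\nu<\pi$ we have $\Psi_\nu\in L^2$, and so $\Psi_\nu=R(\nu)f_\nu$. This identity persists under continuation. If $R$ were regular at $\lambda'$, we would obtain $\Psi=\Psi_{\lambda'}=0$, a contradiction. □

In view of this lemma, part (iii) of the Main Theorem is a consequence of the following result.

5.2 THEOREM. *If $D_m$ has no zero in the open upper half plane, then $(M,g)$ is Euclidean space.*

*Proof.* For $\lambda>0$, the eigenvalues $z_j$ of $S(\lambda)$ lie on the unit circle. Hence
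$$(7)\qquad|D_{\pm m}(\lambda)|^2=\prod_j\big(1+m(m\mp1)\,|z_j-1|^2\big)\ge1 .$$
By 1.4(iii) it follows that $|D_m|\ge1$ on the whole real line. So $D_m$ has a continuous logarithm on the closed upper half plane which vanishes at $0$. Put
$$\Phi(\lambda):=\log D_m(\lambda)-2\pi i\,m\,\alpha\lambda^n,\qquad\phi:=\operatorname{Re}\Phi .$$
Then $\phi=\log|D_m|\ge0$ on $\mathbb R$. By 1.4(ii), $\phi\le C(1+|\lambda|)^n$ on the closed half plane.

By (5), applied to $m$ and to $-m$, and by 1.4(iii), we have $\Phi(\lambda)=O(|\lambda|^{n+2})$ as $\lambda\to0$ along either half of the real axis. The function $\Phi(\lambda)/\lambda^{n+2}$ grows at most polynomially at $0$. By the Phragmén–Lindelöf principle, it is therefore bounded on the upper unit half disc.

Let $l$ be odd with $1\le l\le n+1$. We apply Cauchy's theorem to
$$\Phi(\lambda)\big(\lambda^{-l}-\lambda^l\varrho^{-2l}\big)\frac{d\lambda}\lambda$$
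on the upper half disc of radius $\varrho\ge1$, and take real parts. This gives Carleman's formula
$$(8)\qquad\int_{-\varrho}^{\varrho}\phi(\tau)\big(\tau^{-l-1}-\tau^{l-1}\varrho^{-2l}\big)\,d\tau=-2\varrho^{-l}\int_0^\pi\phi(\varrho e^{i\vartheta})\sin l\vartheta\,d\vartheta .$$

For $l=1$ the left hand side is $O(\varrho^{n-1})$. Hence $\int_0^\pi\phi(\varrho e^{i\vartheta})\sin\vartheta\,d\vartheta=O(\varrho^n)$. Together with the upper bound for $\phi$, this implies
$$\int_0^\pi|\phi(\varrho e^{i\vartheta})|\sin\vartheta\,d\vartheta=O(\varrho^n).$$

Now take $l=n+1$, which is odd. Since $|\sin l\vartheta|\le l\sin\vartheta$ on $[0,\pi]$, the right hand side of (8) is $O(1/\varrho)$. The integrand on the left is nonnegative and increases with $\varrho$. It follows that $\phi=0$ on $\mathbb R$.

Thus equality holds in (7) for both signs. At least one of the numbers $m(m\mp1)$ is positive, so $S(\lambda)=1$ for all $\lambda>0$. Hence $\sigma\equiv0$ and $\beta=0$, and Proposition 2.3 finishes the proof. □

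5.3 *Final Remarks.* (i) Let $n$ be odd. Suppose that every solution of the wave equation with smooth, compactly supported data decays on compact sets faster than any exponential. Then the Laplace transform in time shows that $R(\lambda)$ has no poles, so $(M,g)$ is Euclidean by Theorem 4.2. In particular, Euclidean space is the only compact perturbation which satisfies the strong Huygens principle.

(ii) The number $\mathcal E(M,g)$ is determined by the scattering phase. It is therefore constant along each of the isophasal deformations mentioned in the introduction. Proposition 2.3 explains why these deformations can come close to the Euclidean metric but can never reach it.

(iii) Our lower bounds for the number of resonances are far from the general upper bound $O(r^n)$. We do not know whether every non-Euclidean metric attains that order of growth.

(iv) The proof uses the limit $\lambda\to0$, which is not available in the discrete spectrum of a fixed closed manifold. Whether round spheres and flat tori of dimension at least seven are determined by their spectra is left open here.
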